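\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{quest}[equation]{Question}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\e}{\varepsilon}
\newcommand{\II}{\mathrm{II}}
\DeclareMathOperator{\Hess}{Hess}

\begin{document}

\title[Graphs of groups and negative curvature]
{Graphs of groups and negative curvature for open manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 53C21, Secondary 20E08, 20F65}
\keywords{negative curvature, open manifolds, amalgamated products}

\begin{abstract}
We prove that the fundamental group of a graph of groups is the fundamental group of a complete Riemannian manifold of sectional curvature $\le -1$, provided the vertex groups come from complete $n$-manifolds of bounded nonpositive curvature. Nothing is assumed about the edge groups. In particular, the fundamental group of a complete negatively curved manifold can be any Baumslag--Solitar group, a finitely presented infinite simple group, or a finitely presented group with unsolvable word problem.
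\end{abstract}

\maketitle

\section{Introduction}

All manifolds are smooth, all metrics are Riemannian, and $K$ denotes sectional curvature. Graphs of groups are connected and countable, with injective edge maps.

Which groups are fundamental groups of complete manifolds of $K\le 0$? Such a group is countable and has finite cohomological dimension. To our knowledge, all further restrictions found so far come from fixed point theorems, such as those for random groups~\cite{Gro, NS} and for groups acting on complexes with a large spectral gap~\cite{Wan, IN}. Belegradek~\cite{Bel-obs} found obstructions to $K\le 0$ within a given homotopy type, and surveyed the subject in~\cite{Bel-sur}.

Finiteness of cohomological dimension survives amalgamated products and HNN extensions. It is far from clear that nonpositive curvature should. The classical gluing constructions, as in~\cite{Lee} and~\cite[II.11]{BH}, require each edge group to act in the same way on convex subsets of the two adjacent spaces. In general the two actions are unrelated, and the edge group may be distorted or infinitely generated. We show that none of this matters.

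\begin{thm}\label{thm: main}
Let $G$ be the fundamental group of a graph of groups in which every vertex group is the fundamental group of a complete $n$-manifold with $-1\le K\le 0$, where $n\ge 1$. Then $G$ is the fundamental group of a complete $(3n+2)$-manifold with $K<0$, and of a complete $(3n+3)$-manifold with $K\le -1$.
\end{thm}

A torsion-free discrete subgroup of $GL_m(\R)$ acts freely and properly on the nonpositively curved symmetric space $GL_m(\R)/O(m)$. Hence:

\begin{cor}
Any amalgamated product or HNN extension of torsion-free discrete subgroups of $GL_m(\R)$, along arbitrary subgroups, is the fundamental group of a complete manifold with $K\le -1$.
\end{cor}

\begin{cor}\label{cor: examples}
Each of the following groups is the fundamental group of a complete manifold with $K\le -1$ of the indicated dimension:
\begin{enumerate}
\item any Baumslag--Solitar group $\langle a,b\mid ba^kb^{-1}=a^l\rangle$ with $kl\ne0$, in dimension $6$;
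\item the fundamental group of any graph of countable free groups, and in particular a finitely presented infinite simple group, in dimension $9$;
\item a finitely presented group with unsolvable word problem, in dimension $15$.
\end{enumerate}
\end{cor}

\begin{proof}
For (1) the vertex manifold is a circle. For (2) use complete hyperbolic surfaces, and recall that the simple groups of Burger--Mozes~\cite{BM} are amalgams of free groups. For (3) take a finitely generated subgroup $A\le F_2\times F_2$ with unsolvable membership problem~\cite{Mih}. The HNN extension in which the stable letter $b$ centralizes $A$ is finitely presented, and $w\in F_2\times F_2$ commutes with $b$ if and only if $w\in A$. The vertex manifold is a product of two hyperbolic surfaces.
\end{proof}

We are not aware of earlier complete manifolds of $K\le0$ whose fundamental group is infinite and simple, or is finitely presented with unsolvable word problem.

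The conclusion cannot be improved to pinched negative curvature. In that setting solvable discrete groups are virtually nilpotent~\cite{Bow}, which rules out $\langle a,b\mid bab^{-1}=a^2\rangle$. Parabolic isometries cannot be avoided either, as this group has no proper action by semisimple isometries~\cite[III.$\Gamma$.1.1]{BH}.

Our manifolds have no lower curvature bound, so the theorem cannot be iterated, and we leave the following open.

\begin{quest}
Does Theorem~\ref{thm: main} hold without the lower curvature bound on the vertex manifolds?
\end{quest}

The closest earlier constructions that we know realize graph manifolds and related manifolds as cross-sections of negatively curved ends~\cite{AS, NP, FS, Bel-ends}. Other flexible sources of negative curvature are hyperbolization~\cite{Ont} and the cusp closing in~\cite{Kap}. From these works we take the principle that collapse along a cusp pays for curvature errors. Lemma~\ref{lem: thin} is an infinitesimal form of Anderson's construction for vector bundles~\cite{And}. Proposition~\ref{prop: complete} extends the familiar conformal completion of a manifold with convex boundary, cf.~\cite{PV}.

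Here is the idea of the proof. We build one large cusp, along which the vertex manifolds collapse much faster than the edges of the Bass--Serre tree. In the middle of an edge, the edge group acts on the product of the two adjacent universal covers. Towards either end, the foreign factor is made to collapse slightly \emph{earlier} than the other one. If the collapse is fast enough, this small head start beats any distortion, and the foreign factor can be discarded. At a vertex, the edges leave in different directions of a tiny hyperbolic fiber. They appear one after another as we descend into the cusp, so only finitely many are present over any point. The result has slightly concave boundary, which a conformal change pushes to infinity.

Sections~\ref{sec: complete}--\ref{sec: collapse} contain three general tools. Section~\ref{sec: scales} fixes the data and the rate of collapse. Edges and vertices are treated in Sections~\ref{sec: edge} and~\ref{sec: vertex}, and are joined in Section~\ref{sec: assemble}.

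\section{Completing almost convex domains}\label{sec: complete}

A \emph{domain} in a Riemannian manifold is a closed subset $N$ together with a locally finite family of cooriented hypersurfaces, called \emph{faces}. Each face meets $N$ in a closed set. Near any $x\in N$ the set $N$ is given by the inequalities $h_i\le 0$, where $h_i$ runs over the signed distance functions of the faces through $x$. Let $N^\circ$ be the open set of points of $N$ that lie on no face.

The second fundamental form of a face $\{\phi=0\}$ of $\{\phi\le0\}$ is $\II=\Hess \phi/|\nabla \phi|$. We call $N$ \emph{$\e$-convex} if through each point of $N$ there pass at most four faces, each has $\II\ge-\e$ there, and their outward unit normals have pairwise inner products $\ge-\e$.

A function is \emph{small} if it is as close to zero as we need in the Whitney $C^2$ topology. Small positive functions exist by a partition of unity.

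\begin{prop}\label{prop: complete}
Let $N$ be a $10^{-3}$-convex domain on which $K\le-\frac14$, and which carries a proper function with bounded gradient. Then $N^\circ$ admits a complete metric with $K<0$.
\end{prop}

\begin{proof}
Set $\e=10^{-3}$. Let $\eta$ be the square of a small positive function, so that $|d\eta|^2\le\e\eta$. Let $\varphi$ be a function on $(-\infty,0)$ that vanishes on $(-\infty,-1]$ and has $\varphi'(x)=\beta(x)/|x|$, where $\beta$ is nondecreasing and equals $1$ near $0$. Then $\varphi''\ge\max\{\varphi',\varphi'^2\}$.

Put $H_i=h_i/\eta$ and $u_i=\varphi(H_i)$ near the $i$th face, and extend $u_i$ by zero over $N^\circ$. As $\eta$ is small, at most four of the supports meet at a point, $\Hess h_i\ge-2\e g$ on the support of $u_i$, and $\langle\nabla u_i,\nabla u_j\rangle\ge-5\e|\nabla u_i||\nabla u_j|$. We have
\[
\eta\Hess H_i=\Hess h_i-2\,d\eta\,dH_i-H_i\Hess\eta,
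\qquad
\frac{2\varphi'}{\eta}\,d\eta\,dH_i\le\frac{\varphi''}{2}\,dH_i^2+\frac{2\e\varphi'}{\eta}\,g .
\]
It follows that $\Hess u_i\ge\frac12du_i^2-6\e|\nabla u_i|\,g$.

Let $u=\sum u_i$ and $m=\sum|\nabla u_i|$, so that $|\nabla u|^2\ge m^2/5$. For a plane $\pi$, let $\nabla^\perp u$ be the component of $\nabla u$ orthogonal to $\pi$. The curvature $\widetilde K$ of $e^{2u}g$ satisfies
\[
e^{2u}\widetilde K(\pi)=K(\pi)-\operatorname{tr}_\pi\Hess u-|\nabla^\perp u|^2
\le-\tfrac14+12\e m-\tfrac18|\nabla u|^2<0 .
\]

A path of finite $e^{2u}g$-length has finite $g$-length, so it converges to a point of $N$. This point lies on no face, because $e^u\ge\mathrm{const}/|h_i|$ near any point of the $i$th face. Thus $e^{2u}g$ is complete.
\end{proof}

\section{Thin thickenings}\label{sec: thin}

The next lemma adds normal directions to a negatively curved manifold, with no uniformity assumptions.

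\begin{lem}\label{lem: thin}
Let $U$ be the total space of a Euclidean vector bundle over a Riemannian manifold $\Sigma$ with $K<-\frac14$. Let $A\subset\Sigma$ be closed and $0<\e<\frac1{10}$. Suppose that near $A$ the metric of $\Sigma$ is extended to $U$ so that $K<-\frac14$ and $|\II_\Sigma|<\e$. Then the following extensions exist, and agree near $A$ with the given ones.
\begin{enumerate}
\item The metric extends to a neighborhood of $\Sigma$ with $K<-\frac14$ and $|\II_\Sigma|<\e$.
\item Let $S$ be a hypersurface of $\Sigma$ with $\II>-\e$. Suppose that near $A$ it is extended to a hypersurface of $U$ with $\II>-\e$ whose unit normal is $\e$-close to $T\Sigma$. Then $S$ extends to a hypersurface near $\Sigma$ with $\II>-2\e$ whose unit normal is $\e$-close to $T\Sigma$.
\end{enumerate}
Moreover, if $\eta$ is a small positive function on $\Sigma$, then the boundary of the tube $\{|y|\le\eta\}$ has $\II>-2\e$, and its unit normal is $\e$-close to $(T\Sigma)^\perp$.
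\end{lem}

\begin{proof}
(1) Let $g_1$ be any extension that agrees with the given one near $A$. Let $g_0$ be the average of $g_1$ and its pullback under the geodesic reflection in $\Sigma$. Put $g_2=\chi g_1+(1-\chi)g_0$, where $0\le\chi\le1$, $\chi=1$ near $A$, and $\chi$ is supported where $g_1$ is the given metric.

For $g_2$ the second fundamental form of $\Sigma$ is $\chi\II_\Sigma$. By the Gauss equation, on planes tangent to $\Sigma$ the curvature of $g_2$ is a convex combination of the curvatures of $\Sigma$ and of the given extension. So it is $<-\frac14$ on these planes.

Use the normal exponential map and the normal connection $D$, write $y$ for a normal vector, and add to $g_2$ the tensor
\[
\beta\cdot\big(|y|^2g_\Sigma+|y|^2|Dy|^2-\langle y,Dy\rangle^2\big),
\]
where $\beta\ge0$ is a function on $\Sigma$. This tensor vanishes to second order along $\Sigma$. There it lowers the curvature of a unit decomposable bivector $\omega$ by $\beta(|\omega'|^2+3|\omega''|^2)$, where $\omega'$ and $\omega''$ are the mixed and the normal parts of $\omega$. These vanish together only for planes tangent to $\Sigma$. So we get $K<-\frac14$ along $\Sigma$, and hence nearby, by taking $\beta$ zero near $A$ and large enough elsewhere.

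(2) Choose any extension $\{\phi=0\}$ with the condition on the normal. On $TS$ its second fundamental form is $>-2\e$. Add $\beta\operatorname{dist}(\cdot,\Sigma)^2$ to $\phi$, with $\beta$ as in (1). Along $S$ this keeps the normal, and increases $\II$ on every tangent vector outside $TS$.

For the last claim let $\phi=|y|$, and use local coordinates in which $\Sigma$ is a coordinate plane orthogonal to the remaining coordinate directions. Split a vector as $X+Y$ accordingly, and let $Y'$ be the angular part of $Y$. Locally there are constants $c,C>0$ with
\[
\Hess \phi\,(X+Y)\ge-\big(\e|\nabla \phi|+C\phi\big)|X|^2+\frac{c}{\phi}|Y'|^2-C\big(|X||Y|+|Y|^2\big).
\]
If $X+Y$ is tangent to $\{\phi=\eta\}$, then $|Y-Y'|\le C(\eta+|d\eta|)|X|$. For small $\eta$ the second term absorbs the third, up to an arbitrarily small multiple of $|X|^2$. The claim on normals holds because $d\phi(X)=O(\phi)|X|$.
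\end{proof}

\section{Collapsing fibers}\label{sec: collapse}

We use two standard consequences of the warped product formulas~\cite{BO}.
\begin{itemize}
\item[(W1)] A metric $g_B+\sum f_i^2g_i$ with $K(g_i)\le0$ has $K\le-1$, provided $K(g_B)\le-1$, $\Hess f_i\ge f_ig_B$, and $\langle\nabla f_i,\nabla f_j\rangle\ge f_if_j$ for all $i,j$.
\item[(W2)] Let $b$ be a positive function on $Y\times\R$ and $k>0$. The metric $g'+b^2ds^2$ has $K\le-k$, provided $K(g')\le-k$ and $\Hess_{g'}b(\cdot,s)\ge kb\,g'$ for each $s$.
\end{itemize}
In (W2) the slices $Y\times\{s\}$ are totally geodesic, so the dependence of $b$ on $s$ causes no extra terms.

Call a positive function $F$ on $(-\infty,0]$ \emph{steep} if $\Lambda=F'/F$ is nonincreasing and
\[
\Lambda\ge4,\qquad|\Lambda'|\le\Lambda^2/4,\qquad F\Lambda^3\le1 .
\]
The first two conditions make $F\Lambda^3$ increasing, so the third is only a normalization of $F(0)$. Note that $F''\ge\frac34\Lambda^2F$. \emph{Sufficiently steep} means that $\Lambda$ exceeds a suitable continuous function of $t$.

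\begin{lem}\label{lem: delay}
For any positive continuous functions $\tau(t)$ and $w(t,x)$ there is an arbitrarily steep $F$ such that $\Lambda(t-\tau(t))\ge w(t,1/F(t))$ for all $t\le0$.
\end{lem}

\begin{proof}
Choose $0=t_0>t_1>\dots\to-\infty$ so that $t-\tau(t)\le t_{k+2}$ for $t\in[t_{k+1},t_k]$. We build $\lambda=1/\Lambda$ one interval at a time, subject to $0\le\lambda'\le\frac14$ and $\lambda(t_k)\le(t_k-t_{k+1})/8$. The last inequality lets $\lambda$ drop to any smaller positive value within $[t_{k+1},t_k]$. Once $F$ is known on $[t_{k+1},0]$, we make $\lambda(t_{k+2})$ as small as the points $t\in[t_{k+1},t_k]$ require.
\end{proof}

Now let $Y$ be a Riemannian manifold with $K\le-1$, and let $t\colon Y\to(-\infty,0)$ satisfy $|\nabla t|=1$ and $\Hess t\ge g_Y-dt^2$. Let $E\to Y$ be a fiber bundle with hyperbolic metrics $\gamma$ on the fibers and with an arbitrary horizontal distribution. Let $E_0\subset E$ be a closed set on which $t$ is a proper map to $\R$. Give $E$ the metric
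\[
g=g_Y+\delta(t)^2\gamma,
\]
where $\delta$ is steep with logarithmic derivative $\Lambda$.

In the next lemma the constants in $O(\cdot)$ may depend continuously on $t$, but not on $\delta$. Also $o(1)$ denotes a quantity that is uniformly as small as we wish once $\delta$ is sufficiently steep. For example, $O(\delta\Lambda^2)=o(1)$.

\begin{lem}\label{lem: fibers}
The following hold on $E_0$.
\begin{enumerate}
\item $K\le-1+o(1)$.
\item A fixed hypersurface that cuts the fibers transversally in strictly convex hypersurfaces has $\II\ge-o(1)$, and its unit normal is vertical up to $O(\delta)$.
\item For a function $\phi$ on $Y$, the Hessian of its pullback equals $\Hess\phi$ on horizontal vectors. It is at least $\Lambda\langle\nabla\phi,\nabla t\rangle-O(|\nabla\phi|)$ on vertical unit vectors, and its mixed part is $O(\delta|\nabla\phi|)$.
\item Suppose that horizontal transport is isometric, and that $q\ge0$ is convex on fibers and constant along horizontal curves. Then $\Hess(\delta q)\ge\frac12\delta q\,g$ wherever $q$ is smooth.
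\end{enumerate}
\end{lem}

\begin{proof}
Let $X,X',X''$ be horizontal and $U,U',U''$ vertical unit vectors. The integrability tensor of the submersion is $O(\delta)$. The shape operator of a fiber in the direction $X$ is $\Lambda\,dt(X)+S_X$, where $S$ does not depend on $\delta$. A vertical derivative costs a factor $O(1/\delta)$.

O'Neill's formulas~\cite[9.28]{Bes} show that the curvature tensor equals that of $Y$ up to $O(\delta^2)$ on horizontal vectors, and has constant curvature $-\delta^{-2}$ up to $O(\Lambda^2)$ on vertical vectors. They also give
\begin{gather*}
R(X,X',X'',U)=O(\delta\Lambda),\qquad R(X,X',U,U')=O(1),\\
R(U,U',U'',X)=O(1/\delta),\\
R(X,U,U',X')=-\tfrac{\Hess\delta(X,X')}{\delta}\langle U,U'\rangle
+O\big(1+\Lambda|dt(X)|+\Lambda|dt(X')|\big).
\end{gather*}
In the Codazzi term $R(U,U',U'',X)$ the factor $\Lambda/\delta$ does not occur, because the umbilic part of the shape operator is constant along the fiber.

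Since $\Hess\delta/\delta\ge\frac34\Lambda^2dt^2+\Lambda(g_Y-dt^2)$, the curvature operator is $\le-\Lambda/2$ on mixed bivectors. Split a decomposable bivector into its horizontal, mixed and vertical parts $\omega_0,\omega_1,\omega_2$. As $\omega_0$ is decomposable, the curvature form is at most
\begin{multline*}
-(1-o(1))|\omega_0|^2-\tfrac{\Lambda}{2}|\omega_1|^2-\tfrac1{2\delta^2}|\omega_2|^2\\
+O\big(\delta\Lambda|\omega_0||\omega_1|+|\omega_0||\omega_2|+\delta^{-1}|\omega_1||\omega_2|\big).
\end{multline*}
The cross terms are absorbed when $\delta$ is sufficiently steep. This proves (1).

For (2) take a defining function with positive definite Hessian on the fibers. Its $g$-Hessian is $\ge c\delta^{-2}$ on vertical unit vectors, where $c=c(t)>0$. The mixed part is $O(\Lambda/\delta)$ and the horizontal part is $O(1)$. So the Hessian is $\ge-O(\Lambda^2)$. The gradient has vertical part of size at least $c/\delta$ and horizontal part $O(1)$.

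Part (3) is immediate from the description of the two O'Neill tensors.

In (4) we have $S=0$. The horizontal part of the Hessian is $q\Hess\delta$, and the vertical part is at least $\delta q\Lambda^2$. In the mixed part the two terms $\pm\delta'\,dt\,dq$ cancel, which leaves $O(\delta\Lambda)\,\delta q$.
\end{proof}

\section{The data and the rate of collapse}\label{sec: scales}

We start the proof of Theorem~\ref{thm: main}. Let $M_v=X_v/G_v$ be the vertex manifolds. For an oriented edge $e$ from $v$ to $w$ put
\[
Z_e=X_v/G_e,\qquad P_e=(X_v\times X_w)/G_e .
\]
Let $M,Z,P$ be the disjoint unions of these manifolds. There is a covering $p\colon Z\to M$, a bundle $P\to Z$ with fibers $X_w$, and an identification of $P_e$ with $P_{\bar e}$. Write the metric of $P$ as $g_1+g_2$, where $g_2$ is the metric of the fibers. As the fibers are contractible, $P\to Z$ has a smooth section $u$. Let $q\colon P\to[0,\infty)$ be the fiberwise distance to $u$.

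\subsection*{Bundles}
Let $V\to Z$ be the pullback by $u$ of the vertical tangent bundle. Choose Euclidean vector bundles $E\to M$ of rank $2n+1$ and $W\to P$ of rank $n$ that are stable inverses of the tangent bundles, using the same $W$ on $P_e$ and $P_{\bar e}$. This is possible because $P$ is homotopy equivalent to the $n$-manifold $Z$.

By general position, $p$ lifts to an injective smooth map $\nu$ from $Z$ to the unit sphere bundle of $E$. The bundles $\nu^\perp\subset p^*E$ and $V\oplus u^*W$ are stable inverses of $TZ$ of rank $2n>n$. So they are isomorphic, and we identify them isometrically. We write $\xi=\xi_V+\xi_W$ for vectors of $\nu^\perp$, and fix a metric connection that preserves this splitting.

\subsection*{Exhaustions}
There are proper positive smooth functions $\Psi_M,\Psi_Z,\Psi_P$ on $M,Z,P$ whose gradients and Hessians are bounded by a constant $C$. To get them, average distance functions against a fixed smooth radial kernel in the universal covers, cf.~\cite{CG}, and add constants that grow with the component. This is where the lower curvature bound is used.

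By taking sums we arrange that $\Psi_Z\ge\Psi_M$ and $\Psi_P>\Psi_Z$ after pullback, and that $\Psi_P$ is the same on $P_e$ and $P_{\bar e}$.

\subsection*{Parameters}
Fix a smooth nondecreasing $\alpha\colon\R\to[0,1]$ that equals $0$ on $(-\infty,\frac14]$ and $1$ on $[\frac34,\infty)$. We shall choose, in this order, a small constant $c>0$, a large constant $H$, two steep functions $F$ and $\delta$, and two small positive functions $\eta_1$ and $\eta_2$. From now on $o(1)$ is a quantity that these choices make uniformly as small as we wish. Put
\[
\tau(t)=ce^{2t},\qquad \Lambda=F'/F,\qquad f(t)=F(t-\tau(t)).
\]

Call a quantity \emph{controlled} if it is bounded by a function of $t$ and $1/F(t)$ that does not depend on $F$. Examples are $\Lambda(t)$, the first three derivatives of $u$ on $\{\Psi_Z\le F(t)^{-2}\}$, and any fixed continuous function on $\{\Psi_P\le F(t)^{-2}\}$.

Only finitely many controlled quantities occur below. By Lemma~\ref{lem: delay} we choose $F$ so that $\Lambda\tau^2$ is large, and so that $\Lambda(t-\tau(t))$ exceeds each of these quantities by a large factor. Since $F\Lambda^3\le1$, this gives
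\begin{equation}\label{eq: head start}
(f+f'+|f''|)\cdot(\text{controlled quantity})=o(1).
\end{equation}

Let $R$ be a decreasing function for which $\ell=-R'/R$ satisfies $|\ell'|\le\ell^2$. Define $\Theta_R$ by $\Theta_R(R(\theta))=-\theta$. Then
\begin{equation}\label{eq: inverse}
\Theta_R'=\frac1{\ell R},\qquad|\Theta_R''|\le\frac2{\ell R^2}.
\end{equation}
Write $\Theta$ for $\Theta_R$ when $R=F^{-2}$. Add the constant $F(-H-4)^{-2}$ to the three exhaustions, so that $\Theta(\Psi)\ge H+4$. This only shrinks their sublevel sets. Controlled quantities stay controlled, as the constant is at most $F(t)^{-2}$ whenever $\{\Psi\le F(t)^{-2}\}$ is nonempty.

\begin{lem}\label{lem: lid}
Let $\Psi$ be one of the exhaustions, viewed on a warped product whose fiber is $M$, $Z$ or $P$, and put $\theta=-\Theta(\Psi)$. Suppose that at some point the warping functions $f_i$ of the factors on which $\Psi$ depends satisfy $f_i\ge F(\theta)$ and $|\nabla\log f_i|\le2\Lambda(\theta)$. Then at this point
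\[
|\nabla\Theta(\Psi)|\le CF(\theta)/\Lambda(\theta),\qquad\Hess\Theta(\Psi)=o(1).
\]
\end{lem}

\begin{proof}
By \eqref{eq: inverse} we have $\Theta'=F^2/2\Lambda$ and $|\Theta''|\le F^4/\Lambda$, evaluated at $\theta$. This bounds the gradient. It also bounds the Hessian in fiber directions by $(C+C^2)/\Lambda$, and its mixed part by $2CF$. The Hessian vanishes on the base.
\end{proof}

Give $Y=(-\infty,0)\times M$ and $\widehat Y=(-\infty,0)\times Z$ the metrics $dt^2+F(t)^2g$. They have $K\le-1$ by (W1). Define
\[
h_M=t+\Theta(\Psi_M)\ \text{ on }Y,\qquad h=t+\Theta(\Psi_Z)\ \text{ on }\widehat Y .
\]
The function $t$ is proper on $\{h_M\le H+3\}$ and on $\{h\le H+3\}$. By Lemma~\ref{lem: lid}, wherever $h_M$ or $h$ is nonnegative, its gradient is $\nabla t+o(1)$ and its Hessian is $\ge-o(1)$.

\section{The middle of an edge}\label{sec: edge}

Let $B=(-\infty,0)\times[0,3]$ with the hyperbolic metric $dt^2+e^{2t}ds^2$. The product of $\tau(t)$ and a fixed function of $s$ has gradient and Hessian $O(c)$ on $B$. Put
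\[
T=t-(1-\alpha(s-2))\,\tau(t),
\]
and give $B\times P$ the metric
\[
dt^2+e^{2t}ds^2+F(t)^2g_1+F(T)^2g_2 .
\]
Since $\Hess T\ge g_B-dT^2-O(c)g_B$ on $B$, we have $\Hess F(T)\ge\frac12F'(T)g_B$. So $K\le-1$ by (W1). For $s\le2$ the second warping function is $f(t)$.

Set $R=\tau/F$, and let $\eta_1$ be a small positive function of $(t,s)$ and the point of $Z$. Consider the inequalities
\begin{align}
&h\le0,\label{eq: e1}\\
&T+\Theta(\Psi_P)\le0&&\text{for }s\ge1,\label{eq: e2}\\
&fq\le\alpha(s)\tau(T)+(1-\alpha(s))\eta_1&&\text{for }s\le1,\label{eq: e3}\\
&q\le R\big(T-\alpha(s-1)\tau(t)\big)&&\text{for }1\le s\le2.\label{eq: e4}
\end{align}
The last two agree near $s=1$, so together they define one face.

\begin{prop}\label{prop: edge}
These inequalities define an $o(1)$-convex domain on which $t$ is proper. Near $s=3$ the domains for $e$ and $\bar e$ fit together under $s\mapsto6-s$. Where $h\le0$ and $s\le1$, the submanifold $\{q=0\}$ has second fundamental form $o(1)$.
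\end{prop}

\begin{proof}
We first check that each inequality is strict where it is introduced or dropped.

Near $s=1$, the inequalities \eqref{eq: e1} and \eqref{eq: e3} give $\Psi_P\le\Psi_P\circ u+C\tau/f$. The first summand is controlled, so $\Psi_P<f^{-2}$ and \eqref{eq: e2} is strict.

Near $s=2$, the inequality \eqref{eq: e2} says that $\Psi_P\le F(T)^{-2}$. Thus $q$ is controlled at time $T$. The choice of $F$, applied at time $T$, gives $q<R(T-\tau(T))$, so \eqref{eq: e4} is strict.

Near $s=3$ we have $T=t$, and \eqref{eq: e1} is strict because $\Psi_P>\Psi_Z$. There both the metric and the domain are symmetric in $e$ and $\bar e$. Properness of $t$ is clear.

By Lemma~\ref{lem: lid}, the faces \eqref{eq: e1} and \eqref{eq: e2} have $\II\ge-o(1)$ and unit normals $\nabla t+o(1)$.

For the remaining face, consider a unit speed geodesic in the region $s\le2$. Let $X_1,X_2$ be the components of its velocity along $P$, measured in $g_1,g_2$. Then $|X_1|\le1/F$, $|X_2|\le1/f$, and
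\begin{gather*}
\ddot t=e^{2t}\dot s^2+FF'|X_1|^2+ff'|X_2|^2,\\
\nabla X_1=-2\Lambda\dot tX_1,\qquad\nabla X_2=-2\tfrac{f'}{f}\dot tX_2 .
\end{gather*}
Write $\dot q=q_1+q_2$ accordingly. Where $h\le0$ the term $q_1$ is controlled, and $|q_2|\le|X_2|$. The distance function of a Hadamard manifold is jointly convex, so
\begin{equation}\label{eq: qdd}
\ddot q\ge-2\tfrac{f'}{f}\,\dot t\,q_2-(\text{controlled quantity}).
\end{equation}

\emph{The face \eqref{eq: e3}.} By \eqref{eq: head start} and \eqref{eq: qdd},
\[
(fq)\ddot{\phantom{a}}=f''q\,\dot t^2+f'q\,\ddot t+2f'\dot t\dot q+f\ddot q\ge f'q\,\ddot t-o(1).
\]
The function $r=\alpha(s)\tau(T)$ satisfies $\ddot r\le r_t\ddot t+O(c)$. On the face, $0\le r_t\le2r\le2fq\le f'q$. Hence the defining function has Hessian $\ge-o(1)$. Its gradient has a $g_2$-component of length one, and a $t$-component $\ge-o(1)$.

\emph{The face \eqref{eq: e4}.} Put $\theta=T-\alpha(s-1)\tau(t)$. The face is the zero set of $\theta+\Theta_R(q)$. Since $\theta\le T$, the formulas \eqref{eq: inverse} give, up to absolute constants,
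\[
\Theta_R'\lesssim\frac{f}{\tau\Lambda(T)},\qquad|\Theta_R''|\lesssim\frac{f^2}{\tau^2\Lambda(T)} .
\]
So the unit normal is $\nabla t+o(1)$, and $\Theta_R''\dot q^2=o(1)$. With $x=f|X_2|$ we have
\[
\ddot\theta\ge\tfrac12\Lambda(T)x^2-O(c),\qquad\Theta_R'\ddot q\ge-O(x/\tau)-o(1),
\]
the second by \eqref{eq: qdd}. The sum is $\ge-o(1)$ because $\Lambda\tau^2$ is large.

This proves $o(1)$-convexity. Finally, lift a unit speed geodesic of the warped product $B\times Z$ to $\{q=0\}$ by means of $u$. The acceleration of the lift is bounded by $f+f'$ times a controlled quantity, so it is $o(1)$.
\end{proof}

\section{Vertices and their arms}\label{sec: vertex}

\subsection*{The vertex piece}
Pull $E$ back to $Y$. Regard each fiber as hyperbolic space by identifying $v$ with the point $(\sqrt{1+|v|^2},v)$ of the hyperboloid. A point $\zeta\in\widehat Y$ determines a ray $\R_+\nu(\zeta)$ in the fiber over its image in $Y$. These rays are distinct, and those with $h(\zeta)\le H+3$ form a locally finite family of sheets over $Y$.

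Let $\kappa\ge0$ be a smooth function on $\R$ whose zero set is $(-\infty,H+1]$. By a partition of unity, there is a smooth function $Q_0\ge0$ on the complement of the zero section with the following properties. It is homogeneous of degree two on fibers. Near each ray with $h(\zeta)\le H+2$ it equals
\[
|\xi|^2+\kappa(h(\zeta))|v|^2,
\]
where $\xi$ is the component of $v$ in $\nu^\perp$. It is positive off these rays.

Put $Q=a(t)Q_0$, where $a>0$ is so small that $|v|^2+Q(v)$ has positive definite Hessian on the fibers over $\{h_M\le H+3\}$. In the Klein coordinates $x=v/\sqrt{1+|v|^2}$ the set $\{Q\le1\}$ becomes $\{|x|^2+Q(x)\le1\}$. So its boundary is strictly convex in each fiber.

Along each ray use the Fermi coordinates $(\xi,s)$ given by
\[
v=\xi+\sqrt{1+|\xi|^2}\,\sinh(s+L(t))\,\nu(\zeta).
\]
In them the hyperbolic metric is $\gamma_\perp+(1+|\xi|^2)ds^2$, where $\gamma_\perp$ is the hyperbolic metric on $\nu^\perp$. Take $L$ so large that the half-spaces $\{s\ge-1\}$ with $h(\zeta)\le H+2$ are disjoint, lie where the above formula for $Q_0$ holds, and miss $\{Q\le1\}$ when $h(\zeta)\ge H+\frac32$.

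Choose a horizontal distribution on $E$ such that, in these half-spaces, $s$ is constant and $\xi$ is parallel along horizontal curves. Let $E_0$ be obtained from
\[
\{Q\le1,\ h_M\le H+3\}
\]
by removing the parts $\{s>0\}$ of these half-spaces. The function $t$ is proper on $E_0$.

Give $E$ the metric $g_Y+\delta^2\gamma$ with $\delta$ sufficiently steep. By Lemma~\ref{lem: fibers}, on $E_0$ we have $K\le-1+o(1)$, and the faces $Q=1$ and $h_M=H+3$ have $\II\ge-o(1)$ and almost orthogonal normals. The second face stays away from the half-spaces, as $h_M\le h$.

In the half-spaces the metric has the form
\[
g'+b_0^2\,ds^2,\qquad b_0=\delta\sqrt{1+|\xi|^2}.
\]
Here $g'=g_{\widehat Y}+\delta^2\gamma_\perp$ is a metric on the total space $Y_\perp$ of $\nu^\perp\to\widehat Y$. We apply Lemma~\ref{lem: fibers} to $Y_\perp$ as well, on the set $\{a|\xi|^2\le1,\ h\le H+2\}$.

\subsection*{The arms}
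We prolong the half-spaces to $Y_\perp\times[0,S+2]$, for a constant $S$ given below, with a metric $g'+b^2ds^2$. The arms have to be long where they first appear, and for this we use
\[
b_1=e^t+F(t)^2\Psi_Z .
\]
Note that $b_1\ge1$ where $h\ge0$, and $b_1\le2$ where $h\le0$.

The function $b_1$ is convex. Indeed, consider a unit vector of $\widehat Y$ with components $\dot t$ and $X$. On it $\Hess(F^2\Psi_Z)$ differs from $\Psi_Z\Hess F^2$ by at most $C|X|^2+6C\Lambda F|\dot t||X|$. This is less than half of $\Hess e^t=e^t(\dot t^2+\Lambda|X|^2)$. Thus $\Hess b_1\ge\frac12b_1g$ on $\widehat Y$. Also $\nabla b_1$ makes an angle $o(1)$ with $\nabla t$.

Using $\alpha$, let $b$ pass by convex combinations from $b_0$ to $b_1$ on $[0,1]$, equal $b_1$ on $[1,S]$, pass to $e^t$ on $[S,S+1]$, and equal $e^t$ afterwards. By Lemma~\ref{lem: fibers}(3),(4), each of $b_0,b_1,e^t$ has $g'$-Hessian at least one third of its value. So $K\le-\frac13$ by (W2).

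Choose nonincreasing smooth functions $\rho$ and $\sigma$ on $\R$ with $|\rho''|,|\sigma''|\le c$ such that
\begin{itemize}
\item $\rho$ vanishes exactly on $[H,\infty)$, and $\rho(0)>2S+1$;
\item $\sigma=H+1$ on $(-\infty,2]$, and $\sigma=0$ on $[S-1,\infty)$.
\end{itemize}
This is possible for large $H$, because we can take $S$ of order $\sqrt{H/c}$ and $\rho(0)$ of order $cH^2$. These choices precede that of $F$.

Put $D=\int_0^sb\,ds$ and $r=2(1-\alpha(s-S-1))\,\delta/\sqrt a$. The arms are given by
\begin{align}
&a|\xi|^2\le1,\label{eq: a1}\\
&D\le\rho(h)&&\text{for }s\le S,\label{eq: a2}\\
&h\le\sigma(s)&&\text{for }s\ge1,\label{eq: a3}\\
&\delta|\xi_V|\le r+\eta_1,\quad\delta|\xi_W|\le r+\eta_2&&\text{for }s\ge S+1.\label{eq: a4}
\end{align}
Where $h\ge H$, the inequality \eqref{eq: a2} says that $s\le0$, so it closes off $E_0$. Where $s>0$ it forces $h<H$, so \eqref{eq: a1} continues the face $Q=1$.

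\begin{prop}\label{prop: vertex}
The union of $E_0$ and the arms is an $o(1)$-convex domain on which $t$ is proper. Near $s=S+2$ it is given by $h\le0$, $\delta|\xi_V|\le\eta_1$ and $\delta|\xi_W|\le\eta_2$.
\end{prop}

\begin{proof}
If $h\le0$ and $s\le S$, then $D\le2S+1<\rho(h)$. So the face \eqref{eq: a2} lies in $\{h>0\}$, and by \eqref{eq: a3} it does not reach $s=S$. The inequalities \eqref{eq: a3} and \eqref{eq: a4} are strict where they are introduced, and \eqref{eq: a1} is strict near $s=S+2$.

We estimate the faces in turn. Write $\nabla'$ for the gradient of $g'$. A function $\phi$ on $Y_\perp$ keeps its Hessian on the slices, has no mixed part, and has Hessian $\langle\nabla'\phi,\nabla'b\rangle/b$ on the unit vector $\partial_s/b$.

\emph{The face \eqref{eq: a1}.} On the slices use Lemma~\ref{lem: fibers}(2). The vertical part of $\nabla'b$ points outward, and its horizontal part is $O(\delta'/\delta)\,b$. So in the $s$-direction $\II\ge-O(\delta')=-o(1)$.

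\emph{The face \eqref{eq: a2}.} Because $\partial_sD=b$, the Hessian of $D$ has no mixed part. On the slices it equals $\int_0^s\Hess b\,ds\ge0$, and on $\partial_s/b$ it equals $\langle\nabla'D,\nabla'b\rangle/b\ge0$. Also
\[
\Hess(-\rho(h))=|\rho'|\Hess h-\rho''dh^2\ge-o(1),
\]
and the gradient of $D-\rho(h)$ has length at least one.

\emph{The face \eqref{eq: a3}.} Here $h\ge0$, so $\Hess h\ge-o(1)$. Where $\sigma$ is not locally constant we have $b=b_1\ge1$, and
\[
\Hess(-\sigma(s))=-\sigma''ds^2+2\sigma'\,ds\,\frac{db_1}{b_1}.
\]
By Lemma~\ref{lem: lid}, $db_1/b_1=\mu\,dh+o(1)$ with $\mu=\partial_t\log b_1>0$. On the face $dh=\sigma'ds$. So there the last term equals $2\mu\sigma'^2ds^2\ge0$, up to $o(1)$.

\emph{The faces \eqref{eq: a4}.} The functions $\delta|\xi_V|$ and $\delta|\xi_W|$ are convex by Lemma~\ref{lem: fibers}(4), and their gradients have length at least one. The right-hand sides have gradient and Hessian $o(1)$.

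Finally, in the half-spaces and the arms every outward normal is, up to $o(1)$, a nonnegative combination of $\nabla t$, $\partial_s$, and the vertical gradients of $|\xi|$, $|\xi_V|$, $|\xi_W|$. These vectors have pairwise nonnegative inner products.
\end{proof}

\section{Assembling the manifold}\label{sec: assemble}

Translate the coordinate $s$ of Section~\ref{sec: edge} so that it runs over $[S+3,S+6]$. We join each arm to the corresponding half of an edge by two applications of Lemma~\ref{lem: thin}. Each is made over a neighborhood of the domain on which the above estimates hold.

\subsection*{The directions $V$}
On the part of $(-\infty,0)\times\R\times Z$ near $\{h\le0,\ S+2\le s\le S+3\}$, which we call $\Sigma$, take the metric
\[
dt^2+e^{2t}ds^2+F^2g_1+\alpha(s-S-2)\,f^2u^*g_2 .
\]
By \eqref{eq: head start} the last summand has $C^2$ norm $o(1)$. So $K\le-1+o(1)$ on $\Sigma$, and the face $h=0$ has $\II\ge-o(1)$.

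The total space of $V$ over $\Sigma$ already carries a metric near both ends. Near $s=S+2$ it is the totally geodesic submanifold $\{\xi_W=0\}$ of the arm, in which $\Sigma$ is totally geodesic. Near $s=S+3$ the fiberwise exponential map identifies it with the manifold of Section~\ref{sec: edge}, and $\Sigma$ with $\{q=0\}$. There $\II_\Sigma=o(1)$ by Proposition~\ref{prop: edge}.

Lemma~\ref{lem: thin} extends the metric and the face $h=0$ across $\Sigma$. Rescale the norm of $V$ by a positive function that equals $\delta$ near $s=S+2$ and $f$ near $s=S+3$. For small $\eta_1$, the boundary of the tube of radius $\eta_1$ joins the first face in \eqref{eq: a4} to the face \eqref{eq: e3}.

\subsection*{The directions $W$}
For each unoriented edge we now have an $o(1)$-convex domain of dimension $2n+2$ with $K<-\frac14$. It runs from the submanifold $\{\xi_W=0\}$ of one arm to that of the other. It maps to $P_e$, by a map that factors through $u$ on each of the two arms. Pull back $W$.

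Near the two ends, the arms provide a metric on the total space of $W$ and extensions of the faces. Extend these by Lemma~\ref{lem: thin}. For small $\eta_2$, a tube of radius $\eta_2$ continues the second face in \eqref{eq: a4} from one arm to the other.

\begin{proof}[Proof of Theorem~\ref{thm: main}]
The union $N$ of all the pieces has dimension $3n+2$, is $o(1)$-convex, and has $K\le-\frac14$. In the two thickenings we can extend $t$ so that its gradient along the zero section is bounded, by interpolating with the nearest point projection. If the tubes are thin enough, $t$ is then a proper function on $N$ with bounded gradient. By Proposition~\ref{prop: complete}, the manifold $N^\circ$ has a complete metric with $K<0$.

It remains to find $G$ in its fundamental group. Let $\mathcal G$ be obtained from $M$ by attaching a cylinder $P_e\times[-1,1]$ for each unoriented edge, along the projections of $P_e$ to the two vertex manifolds. Then $\pi_1(\mathcal G)=G$. The bundle projections define a map $N^\circ\to\mathcal G$. It sends the vertex piece and the region $s\le S+4$ to $M$, and the region $S+4\le s\le S+6$ to half of a cylinder.

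This map has a homotopy section. Choose very negative continuous functions $t_M$ on $M$ and $t_P$ on $P$, with $t_P$ the same on $P_e$ and $P_{\bar e}$. Send $x\in M$ to the origin of the fiber of $E$ over $(t_M(x),x)$. For $y\in P$ over $z\in Z$, send the corresponding half of a generator of the cylinder to the following path.
\begin{enumerate}
\item Move along the zero section from the level $t_M(p(z))$ to the level $t_P(y)$.
\item Follow the ray through $\nu(z)$, the core of the arm, and then $\{q=0\}$, up to $s=S+5$.
\item As $s$ increases to $S+6$, move along the geodesic from $u(z)$ to $y$ in the fiber of $P\to Z$.
\end{enumerate}
If $t_M$ and $t_P$ are negative enough, all the defining inequalities are strict along this path. The composite $\mathcal G\to N^\circ\to\mathcal G$ is homotopic to the identity, by contracting along the fibers of $P\to Z$.

Thus $G$ embeds in the fundamental group of a component of $N^\circ$. The corresponding cover $(N_G,g)$ is a complete $(3n+2)$-manifold with $K<0$ and fundamental group $G$. By (W1) the complete metric $dr^2+e^{2r}g$ on $\R\times N_G$ has $K\le-1$.
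\end{proof}

\begin{thebibliography}{BelO}
\small

\bibitem[AS]{AS} U.~Abresch and V.~Schroeder, \emph{Graph manifolds, ends of negatively curved spaces and the hyperbolic 120-cell space}, J. Differential Geom. \textbf{35} (1992).

\bibitem[And]{And} M.~T. Anderson, \emph{Metrics of negative curvature on vector bundles}, Proc. Amer. Math. Soc. \textbf{99} (1987).

\bibitem[BelE]{Bel-ends} I.~Belegradek, \emph{An assortment of negatively curved ends}, arXiv:1212.3828.

\bibitem[BelO]{Bel-obs} I.~Belegradek, \emph{Obstructions to nonpositive curvature for open manifolds}, Proc. Lond. Math. Soc. (3) \textbf{109} (2014).

\bibitem[BelS]{Bel-sur} I.~Belegradek, \emph{Topology of open nonpositively curved manifolds}, arXiv:1306.1256.

\bibitem[Bes]{Bes} A.~L. Besse, \emph{Einstein manifolds}, Springer, 1987.

\bibitem[BO]{BO} R.~L. Bishop and B.~O'Neill, \emph{Manifolds of negative curvature}, Trans. Amer. Math. Soc. \textbf{145} (1969).

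\bibitem[Bow]{Bow} B.~H. Bowditch, \emph{Geometrical finiteness with variable negative curvature}, Duke Math. J. \textbf{77} (1995).

\bibitem[BH]{BH} M.~R. Bridson and A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem[BM]{BM} M.~Burger and S.~Mozes, \emph{Lattices in product of trees}, Publ. Math. IH\'ES \textbf{92} (2000).

\bibitem[CG]{CG} J.~Cheeger and M.~Gromov, \emph{Chopping Riemannian manifolds}, in: Differential geometry, Pitman Monogr. Surveys Pure Appl. Math. \textbf{52}, 1991.

\bibitem[FS]{FS} K.~Fujiwara and T.~Shioya, \emph{Graph manifolds as ends of negatively curved Riemannian manifolds}, Geom. Topol. \textbf{24} (2020), 2035--2074.

\bibitem[Gro]{Gro} M.~Gromov, \emph{Random walk in random groups}, Geom. Funct. Anal. \textbf{13} (2003).

\bibitem[IN]{IN} H.~Izeki and S.~Nayatani, \emph{Combinatorial harmonic maps and discrete-group actions on Hadamard spaces}, Geom. Dedicata \textbf{114} (2005).

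\bibitem[Kap]{Kap} M.~Kapovich, \emph{A note on Selberg's Lemma and negatively curved Hadamard manifolds}, arXiv:1808.01602.

\bibitem[Lee]{Lee} B.~Leeb, \emph{3-manifolds with(out) metrics of nonpositive curvature}, Invent. Math. \textbf{122} (1995).

\bibitem[Mih]{Mih} K.~A. Mihailova, \emph{The occurrence problem for direct products of groups}, Dokl. Akad. Nauk SSSR \textbf{119} (1958).

\bibitem[NS]{NS} A.~Naor and L.~Silberman, \emph{Poincar\'e inequalities, embeddings, and wild groups}, Compos. Math. \textbf{147} (2011).

\bibitem[NP]{NP} T.~T. Nguyen Phan, \emph{On finite volume, negatively curved manifolds}, preprint, 2011.

\bibitem[Ont]{Ont} P.~Ontaneda, \emph{Riemannian hyperbolization}, Publ. Math. IH\'ES \textbf{131} (2020).

\bibitem[PV]{PV} S.~Pigola and G.~Veronelli, \emph{The smooth Riemannian extension problem}, Ann. Sc. Norm. Super. Pisa Cl. Sci. (5) \textbf{20} (2020).

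\bibitem[Wan]{Wan} M.-T. Wang, \emph{A fixed point theorem of discrete group actions on Riemannian manifolds}, J. Differential Geom. \textbf{50} (1998).

\end{thebibliography}

\end{document}
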